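\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\ok}{\overline{k}}
\newcommand{\C}{C_\infty}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
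\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\br}[1]{\langle#1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\trdeg}{tr.deg}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Gamma values and their derivatives]{Algebraic independence of gamma values and their derivatives over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the algebraic relations among all Taylor coefficients of Thakur's geometric Gamma function at all algebraic points, the rational points included, and we do so over every global function field. The translation, reflection and multiplication formulas account for all of them, and we give an explicit transcendence basis.
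\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of Results}

\subsection{Gamma Values and Their Derivatives}

Fix a finite field $\Fq$ of characteristic $p$, and for the moment take $A=\Fq[\theta]$ and $k=\Fq(\theta)$. Write $\C$ for a completed algebraic closure of $\Fq(\!(1/\theta)\!)$, $\ok$ for the algebraic closure of $k$ in it, $\tpi$ for the Carlitz period, and $A_+$ for the set of monic polynomials. The geometric Gamma function of Thakur \cite{Th91} is
\[
\Gamma(X):=\frac1X\prod_{a\in A_+}\Bigl(1+\frac Xa\Bigr)^{-1}.
\]
Thakur and Sinha \cite{Sinha} proved the transcendence of $\Gamma(r)$ for certain $r\in k$. Brownawell and Papanikolas then treated all rational arguments simultaneously.

\begin{theorem}[Brownawell-Papanikolas \cite{BP}]\label{T:BP}
Suppose that $q>2$, that $r_1,\dots,r_t\in k\smallsetminus A$, and that no two of the $\Gamma(r_i)$ are linked by a bracket relation. Then $1,\tpi,\Gamma(r_1),\dots,\Gamma(r_t)$ are linearly independent over $\ok$.
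\end{theorem}

Brackets are recalled below. The passage from linear to algebraic independence came soon afterwards.

\begin{theorem}[Anderson-Brownawell-Papanikolas \cite{ABP}]\label{T:ABP}
For non-constant $f\in A_+$, the numbers $\tpi$ and $\Gamma(r)$, $r\in f^{-1}A\smallsetminus A$, generate a field of transcendence degree $1+\frac{q-2}{q-1}\#(A/f)^\times$ over $\ok$.
\end{theorem}

Chang, Papanikolas and Yu \cite{CPY} adjoined the Carlitz zeta values to this theorem, and Wei \cite{Wei} extended it to the two-variable Gamma function. These results all concern rational arguments and the ring $\Fq[\theta]$.

The literature says much less about the derivatives of $\Gamma$, even at rational points. The Taylor coefficients of $\Gamma'/\Gamma$ are, up to sign, the Hurwitz sums $\sum_a(a+r)^{-s}$. At $r=0$ these are the zeta values, whose relations were found by Chang and Yu \cite{CY}. For $s=1$ and prime denominators they amount to the $L$-values studied by Lutes and Papanikolas \cite{LP}. Harada \cite[\S1.1.4]{Harada} leaves the independence of these polygamma values as a problem. Moreover, in characteristic $p$ the logarithmic derivative recovers only part of the Taylor expansion of $\Gamma$.

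Our aim is to treat the whole expansion. The method also removes the restrictions to rational arguments and to the polynomial ring, so we pass at once to the general setting.

\subsection{The Known Dependencies}\label{SS:dep}

From now on $k$ is any global function field with constant field $\Fq$, $\infty$ is a place of any degree $d$, and $A$ is the ring of functions regular away from $\infty$. We define $k_\infty$, $\C$ and $\ok$ accordingly. Put $\deg a=-d\ord_\infty a$ and $\abs a=q^{\deg a}$, and use the same notation for ideals. Fix an open subgroup $U\subset k_\infty^\times$ of finite index $w$, call its elements \emph{positive}, and write $S_+:=S\cap U$ for a set $S$. For a non-zero fractional ideal $I$, set
\[
\Gamma(X;I):=\frac1X\prod_{a\in I_+}\Bigl(1+\frac Xa\Bigr)^{-1},\qquad
e_I(X):=X\prod_{0\ne a\in I}\Bigl(1+\frac Xa\Bigr).
\]
The \emph{classical case} is $A=\Fq[\theta]$ with $U$ the group of monic series, so that $w=q-1$. For a pair $\tau=(x,I)$ with $x\in\ok$, write
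\[
\Gamma(x+X;I)=X^{-\epsilon}\sum_{j\ge0}\Gamma_j(\tau)X^j,\qquad
\gamma_j(\tau):=\Gamma_j(\tau)/\Gamma_0(\tau),
\]
where $\epsilon\in\{0,1\}$ is chosen to make $\Gamma_0(\tau)\neq0$. Away from the poles, $\Gamma_j$ is the $j$-th divided derivative.

By the theory of Drinfeld and Hayes \cite[Chs.~4, 7]{Goss}, there is a $\tpi\in\C^\times$ such that each $\tpi I$ is the lattice of a Drinfeld module over $\ok$. Put $\be(x):=\tpi e_A(x)$. Then $\tpi e_I(X/\tpi)$ has algebraic coefficients, $\tpi e_I(r)\in\ok$ for $r\in k$, and $\tpi e_I(cx)$ is algebraic over $\ok(\be(x))$ for $c\in k$.

Let $\doteq$ denote equality up to a factor in $k(X)^\times$. The functional equations, due to Thakur in the classical case, are
\begin{gather}
\Gamma(c(X+a);cI)\doteq\Gamma(X;I)\qquad(c\in k_+,\ a\in I),\label{E:trans}\\
\prod_{c\in k^\times/k_+}\Gamma(cX;cI)\doteq\frac1{e_I(X)},\label{E:refl}\\
\prod_{r\in J/I}\frac{\Gamma(X+r;I)}{\Gamma_0(r,I)}\doteq\Gamma(X;J)\qquad(I\subset J).\label{E:mult}
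\end{gather}
To check them, note that for $r\in k$ we have $(a+r)/a\in U$ for all but finitely many $a\in I$. Hence $\Gamma(X+r;I)/\Gamma_0(r,I)\doteq\prod_{a\in(r+I)_+}(1+X/a)^{-1}$. If $r\in I$, then also $\Gamma_0(r,I)\in k$, because translation by $r$ permutes the elements of $I_+$ of each large degree. The three equations follow.

Fix a non-zero proper ideal $\ff\subset A$. Let $\cI$ be the group of fractional ideals prime to $\ff$, let $\cP$ be the subgroup of those $aA$ with $a\equiv1\bmod\ff$, and let $\cP_+$ be the subgroup where in addition $a\in U$. Put
\[
G:=\cI/\cP_+,\qquad \Sigma:=\cP/\cP_+\simeq k_\infty^\times/U,\qquad
h:=[G:\Sigma]=\frac{\#\mathrm{Pic}(A)\cdot\#(A/\ff)^\times}{q-1}.
\]
For $r\in k$, the \emph{order} of $(r,I)$ is the annihilator of $r$ in $k/I$. The pair has \emph{level} $\ff$ if its order divides $\ff$, and it is \emph{primitive} if its order is $\ff$. We call $(r,I)$ and $(c(r+a),cI)$ \emph{equivalent} when $c\in k_+$ and $a\in I$. The group $G$ acts on the classes of level $\ff$, and the primitive classes form one free orbit (Section~\ref{SS:ray}).

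\begin{definition}
The \emph{bracket} of a rational pair is the eventual value, as $N\to\infty$, of
\[
\br{r,I}:=\#\{a\in(r+I)_+:\deg a<N\}-\#\{a\in I_+:\deg a<N\}.
\]
For $\tau$ of level $\ff$, let $\St(\tau)$ be the function $\fb\mapsto\br{\fb\tau}$ on $G$.
\end{definition}

In the classical case $\br{r,A}$ is $1$ if the fractional part of $r$ is monic and $0$ otherwise. The link excluded in Theorem~\ref{T:BP} is $\St(r_i,A)=\St(r_j,A)$.

\subsection{Main Theorem}

Let $x_1,\dots,x_m\in\ok$, $m\ge0$, have non-zero and pairwise non-proportional images in the $k$-vector space $\ok/k$. Number them so that the first $n$ images are a basis of their span. Let $\cX$ consist of all rational pairs of level $\ff$ and all pairs
\begin{equation}\label{E:irr}
(c(x_i+r),cA),\qquad 1\le i\le m,\quad c\in k^\times,\quad r\in\ff^{-1}.
\end{equation}
Nothing is lost by restricting to such sets. Given finitely many pairs $(y,I)$ with $y\in\ok\smallsetminus k$, we can choose the $x_i$ so that each $y$ lies in some $cx_i+k$ with $0\ne c\in I$. Then \eqref{E:mult}, applied to $cA\subset I$, expresses $\Gamma(y+X;I)$ through $\cX$, provided that $\ff$ is sufficiently divisible.

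Choose three subsets of $\cX$ as follows.
\begin{itemize}
\item $B_0$ is any set of $(w-1)h$ pairs of level $\ff$ whose functions $\St(\tau)$ are linearly independent modulo constants. Such sets exist by Proposition~\ref{P:dist}.
\item $B_1$ represents the primitive classes, with one class omitted from each $\Sigma$-orbit.
\item $B'$ consists of the pairs \eqref{E:irr} in which $r$ runs over representatives of $\ff^{-1}/A$, and $c$ over representatives of $k^\times/k_+$ with one class omitted.
\end{itemize}

\begin{theorem}\label{T:main}
Let $\ell\ge0$.
\begin{enumerate}
\item[(a)] The following numbers are algebraically independent over $\ok$:
\begin{gather*}
\tpi,\qquad \be(x_1),\dots,\be(x_n),\qquad \Gamma_0(\tau)\quad(\tau\in B_0\cup B'),\\
\gamma_j(\tau)\quad(\tau\in B_1\cup B',\ 1\le j\le\ell).
\end{gather*}
\item[(b)] The relations of Section~\ref{SS:dep} make every $\Gamma_j(\tau)$, $\tau\in\cX$, $j\le\ell$, algebraic over the field generated by these numbers. Consequently
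\[
\trdeg_{\ok}\ok\bigl(\tpi,\ \Gamma_j(\tau):\tau\in\cX,\ 0\le j\le\ell\bigr)
=1+n+(\ell+1)(w-1)(h+m\abs\ff).
\]
\end{enumerate}
\end{theorem}

This is the sense in which the functional equations explain all relations. Our first corollary is the classical case with $m=0$. It settles the polygamma problem at rational points, and for $\ell=0$ it is Theorem~\ref{T:ABP}.

\begin{corollary}\label{C:rat}
In the classical case, let $f\in A_+$ be non-constant. The numbers $\tpi$ and $\Gamma_j(r,A)$, $r\in f^{-1}A$, $0\le j\le\ell$, generate a field of transcendence degree
\[
1+(\ell+1)\,\frac{q-2}{q-1}\,\#(A/f)^\times.
\]
\end{corollary}

\begin{corollary}\label{C:one}
If $w>1$ and $x\in\ok\smallsetminus I$, then $\tpi$ and all the $\Gamma_j(x,I)$, $j\ge0$, are algebraically independent over $\ok$.
\end{corollary}

Theorem~\ref{T:BP} itself now takes the following form.

\begin{corollary}\label{C:lin}
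In the classical case with $q>2$, let $y_1,\dots,y_t\in\ok\smallsetminus A$ be pairwise incongruent modulo $A$, and suppose that no two rational $y_i$ are linked by a bracket relation. Then $1$, $\tpi$ and all the $\Gamma_j(y_i,A)$, $j\ge0$, are linearly independent over $\ok$.
\end{corollary}

There is also a consequence for abelian $L$-values. Extend the homomorphism $\cP\to k^\times$, $aA\mapsto a$ (where $a\equiv1\bmod\ff$), to a homomorphism $\fb\mapsto[\fb]$ from $\cI$ to $\ok^\times$. For $s\ge1$ and $D\colon G\to\ok$, put $L(s,D):=\sum D(\fb)[\fb]^{-s}$, summed over the integral $\fb\in\cI$. For a character $\chi\colon G\to\ok^\times$ one has $L(ps,\chi^p)=L(s,\chi)^p$, and $L(s,\chi)\in\ok\,\tpi^s$ if $\chi|_\Sigma=1$.

\begin{corollary}\label{C:L}
The numbers $\tpi$ and $L(s,\chi)$, where $p\nmid s$ and $\chi|_\Sigma\ne1$, are algebraically independent over $\ok$.
\end{corollary}

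The closest earlier results in this direction are \cite{CY}, \cite{LP} and the work of Green and Ngo Dac \cite{GN} on elliptic curves. Our method needs the arguments to be algebraic. We do not prove a statement of Schanuel type for transcendental arguments.

\subsection{Outline of the Paper}

Section~\ref{S:dist} draws the consequences of the functional equations. For the values this follows Kubert's treatment of distributions \cite{Kubert}.

For the independence we study the partial products of $\Gamma$ as sequences. In Section~\ref{S:sol} we show that they satisfy a triangular system of non-linear Mahler equations. The interpolation result behind this is a version of Anderson's theory of solitons \cite{And92,And94,And07}, and its proof by shtuka functions (cf.\ \cite{Th93}) follows his ideas.

In Section~\ref{S:fun} we prove that these sequences are algebraically independent. Relations at irrational points are excluded by the position of the poles of $\Gamma$, and those at rational points by reduction modulo primes of large degree.

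Section~\ref{S:ind} passes from the sequences to their limits. Denis \cite{Denis} introduced Mahler's method \cite{Nishioka} into the study of periods in characteristic $p$, and Fernandes \cite{Fernandes} proved the analogue of Nishioka's theorem for linear systems. Our system is not linear, its solutions have transcendental coefficients, and the relevant heights are only $O(Nq^N)$. We therefore prove a criterion suited to it. Theorems~\ref{T:BP} and \ref{T:ABP} are not used. Section~\ref{S:ex} contains examples.

\section{Distributions and Bracket Relations}\label{S:dist}

\subsection{Ray Classes}\label{SS:ray}

By Riemann-Roch, $I$ meets every ball of sufficiently large radius in $k_\infty$. Hence each set $r+I$ meets each coset of $U$ in an infinite set.

For $\fm\mid\ff$, let $G_\fm$ be the quotient of $G$ obtained by using the modulus $\fm$, and let $\cD_\fm$ be the set of classes of pairs of order $\fm$. Taking $r$ positive, the rule $(r,I)\mapsto r\fm I^{-1}$ gives a bijection $\cD_\fm\to G_\fm$. Its inverse sends an integral ideal $\fa$ to $(1,\fm\fa^{-1})$; compare \cite{DR}. We let $G$ act on $\cD_\fm$ through this bijection. Explicitly, for integral $\fb\in\cI$,
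\begin{equation}\label{E:act}
\fb^{-1}(r,I)=(r',\fb I),\qquad\text{where}\quad r'+\fb I=(r+I)\cap\ff^{-1}\fb I.
\end{equation}
The group $\Sigma\simeq k^\times/k_+$ acts through the maps $(r,I)\mapsto(cr,cI)$.

We shall use the following remark twice. Let $(r,I)$ have order $\fm$, and let $\fp$ be prime. The pairs
\begin{equation}\label{E:above}
(r',\fp I),\qquad r'\in(r+I)/\fp I,
\end{equation}
have order $\fm\fp$ and lie over $(r,I)$ under $G_{\fm\fp}\to G_\fm$, with one exception when $\fp\nmid\fm$. The exception has $r'\in\fm^{-1}\fp I$ and is of order $\fm$.

\subsection{Relations among Values}

Let $\cU$ be the $\QQ$-vector space generated by a symbol $[\tpi]$ and the classes $[r,I]$ of rational pairs of all levels, subject to
\begin{gather*}
[0,I]=0,\qquad\sum_{c\in k^\times/k_+}[cr,cI]=[\tpi]\quad(r\notin I),\\
\sum_{r'\in(r+I)/\fa I}[r',\fa I]=[r,I]+\kappa_\fa(I),\qquad
\kappa_\fa(I):=\sum_{r'\in I/\fa I}[r',\fa I].
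\end{gather*}
By \eqref{E:trans}--\eqref{E:mult}, $\Gamma_0$ induces a linear map $\cU\to\C^\times/\ok^\times$ with $[\tpi]\mapsto\tpi$. Counting shows that the bracket induces a linear map $\cU\to\QQ$ with $[\tpi]\mapsto1$. By \eqref{E:act}, the inverse limit of the groups $G$ permutes the relations. So $G$ acts on the span $\cU_\ff$ of $[\tpi]$ and the pairs of level $\ff$, and $\St$ extends to a linear map $\cU_\ff\to\QQ^G$.

\begin{proposition}\label{P:dist}
The space $\cU_\ff$ has dimension $1+(w-1)h$, and $\St$ is injective on it.
\end{proposition}

\begin{proof}
Call a complex character of $G$ \emph{odd} if it is non-trivial on $\Sigma$. There are $(w-1)h$ of these.

A. We bound the dimension from above, working modulo $[\tpi]$. On functions of $I$ which are invariant under $k_+$, define $(T_\fa R)(I):=\abs\fa R(\fa I)$. The relations give $\kappa_{\fa\fb}=\kappa_\fa+T_\fa\kappa_\fb$, and so $(T_\fa-1)\kappa_\ff=(T_\ff-1)\kappa_\fa$. Some power of $T_\ff$ is a scalar greater than $1$, so $T_\ff-1$ is invertible. With $R:=(T_\ff-1)^{-1}\kappa_\ff$ we get $\kappa_\fa=(T_\fa-1)R$ for every $\fa$. The elements $\{r,I\}:=[r,I]-R(I)$ therefore satisfy
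\[
\sum_{r'\in(r+I)/\fa I}\{r',\fa I\}=\{r,I\},\qquad\sum_c\{cr,cI\}=0,
\]
and $[r,I]=\{r,I\}-\{0,I\}$.

After tensoring with $\CC$, our space is thus spanned by the $v_\chi(\tau):=\sum_{\fb\in G}\chi(\fb)\{\fb\tau\}$. If $\tau$ has order $\fm$, this element vanishes unless $\chi$ is odd and factors through $G_\fm$, and up to a scalar it depends only on $\chi$ and $\fm$. If $\chi$ factors through $G_\fm$ and $\fm\fp\mid\ff$, then the pairs of order $\fm\fp$ in \eqref{E:above} all have the same $v_\chi$. The relation for $\fa=\fp$ shows that this is a multiple of $v_\chi(\tau)$. Hence each odd $\chi$ contributes at most one dimension.

B. It remains to show that the complex span $V$ of $\St(\cU_\ff)$ contains every odd character. It contains the constants and is stable under translation. Let $Z(r,I)$ be the value at $s=0$ of $\sum_{a\in(r+I)_+}\abs a^{-s}$, so that $\br{r,I}=Z(r,I)-Z(0,I)$. Then
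\[
\sum_{r\in\ff^{-1}I/I}\br{r,I}=Z(0,\ff^{-1}I)-\abs\ff Z(0,I).
\]
A translation operator minus $\abs\ff$ is invertible, so $V$ contains $\fb\mapsto Z(\fb(0,I))$. It therefore contains $\fb\mapsto Z(\fb\tau)$ for every $\tau$ of level $\ff$.

Let $\chi$ be odd, and let the order of $\tau$ be the finite part of its conductor. Then $\sum_\fb\chi(\fb)Z(\fb\tau)$ is a non-zero multiple of the value at $0$ of the primitive complex $L$-function of $\chi$, with the Euler factor at $\infty$ removed. The complete $L$-function is finite and non-zero at $0$, by the functional equation and non-vanishing at $1$. The factor at $\infty$ is finite and non-zero because $\chi$ is odd. Thus $\chi^{-1}\in V$.
\end{proof}

It follows that $[\tpi]$ and $B_0$ form a basis of $\cU_\ff$. Using \eqref{E:trans} and \eqref{E:refl} for the pairs \eqref{E:irr}, we conclude that each $\Gamma_0(\tau)$, $\tau\in\cX$, is a monomial with rational exponents in the $\Gamma_0(\tau')$, $\tau'\in B_0\cup B'$, times an element algebraic over $\ok(\tpi,\be(x_1),\dots,\be(x_n))$.

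\subsection{Relations among Derivatives}

\begin{proposition}\label{P:der}
Let $F_j$ be the algebraic closure of the field generated over $\ok$ by $\tpi,\be(x_1),\dots,\be(x_n)$ and the $\gamma_i(\tau)$ with $\tau\in B_1\cup B'$, $i\le j$. Then $\gamma_j(\tau)\in F_j$ for all $\tau\in\cX$.
\end{proposition}

\begin{proof}
We use induction on $j$. Divide the expansions of \eqref{E:trans}--\eqref{E:mult} by their leading terms and compare coefficients of $X^j$. Whenever the pairs involved lie in $\cX$, we obtain in the $\ok$-vector space $\C/F_{j-1}$
\begin{gather*}
c^j\gamma_j(c(x+a),cI)=\gamma_j(x,I)\qquad(c\in k_+,\ a\in I),\\
\sum_{c\in k^\times/k_+}c^j\gamma_j(cx,cI)=0,\qquad
\sum_{r\in J/I}\gamma_j(x+r,I)=\gamma_j(x,J).
\end{gather*}
The first two relations settle the primitive pairs and the pairs \eqref{E:irr}.

Now let $(r,I)$ have order $\fm$ with $\fm\fp\mid\ff$, and assume the claim for order $\fm\fp$. Choose $t\ge1$ with $\fp^t=bA$, where $b$ is positive and, if $\fp\nmid\fm$, congruent to $1$ modulo $\fm$. If $\fp\mid\fm$, the third relation and \eqref{E:above} give the claim directly. Otherwise we apply them $t$ times to get $\gamma_j(r,I)\equiv\gamma_j(br,bI)\equiv b^{-j}\gamma_j(r,I)$ modulo $F_j$. As $b^j\ne1$, the claim follows.
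\end{proof}

\section{Difference Equations Arising from Solitons}\label{S:sol}

\subsection{Frobenius Sequences}

Call $(K,\nu)$ \emph{admissible} if $K\subset\ok$ is a finite normal extension of $k$ containing $\FF_{q^\nu}$ whose closure in $\C$ is $\FF_{q^\nu}(\!(\zeta)\!)$, with $\zeta\in K$. Every finite extension of $k$ lies in such a $K$, and $\nu$ can be made divisible by any given integer.

A \emph{$K$-sum} is a sequence $N\mapsto\sum_i\alpha_i\beta_i^{q^N}$, with finitely many $\alpha_i\in\ok$ and $\beta_i\in K$. Expand the $\beta_i$ in powers of $\zeta$. We see that on each residue class modulo $\nu$, a $K$-sum is the value of a fixed convergent Laurent series at
\[
z_N:=\zeta^{q^N}.
\]
So on each class the $K$-sums form a domain whose non-zero elements have finitely many zeros. We identify sequences which agree for large $N$.

\begin{definition}
A sequence indexed by the multiples of $d$ is a \emph{Frobenius sequence} if, for some admissible $(K,\nu)$, it is a quotient of $K$-sums on each class modulo $\nu$.
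\end{definition}

These sequences form a ring stable under $N\mapsto N+d$. Those with finitely many zeros are units.

\subsection{Truncated Exponentials}

Fix a uniformizer $\varpi\in k$ at $\infty$ and an element $r_0\in k\smallsetminus A$. Put
\[
I_N:=\{a\in I:\deg a<N\},\qquad
e_{I,N}(X):=X\prod_{0\ne a\in I_N}\Bigl(1+\frac Xa\Bigr),\qquad
\pi_N:=\frac1{e_{A,N}(r_0)}.
\]
The polynomials $e_{I,N}$ are $\Fq$-linear.

\begin{proposition}\label{P:sol}
Fix $I$, an integer $i$ and $r\in k$, and write $\varepsilon_N:=e_{I,N+i}$. The following are Frobenius sequences:
\begin{enumerate}
\item[(a)] $\pi_N\varepsilon_N(r)$;
\item[(b)] $\pi_N\varepsilon_N(a_N)$, where $a_N\in I$ and $\deg(a_N-r\varpi^{-N/d})<N+i$;
\item[(c)] each coefficient of $\pi_N\varepsilon_N(X/\pi_N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on the curve of $k$, of genus $g$, with scalars extended to $\ok$. A superscript $(t)$ raises coefficients to the power $q^t$. Let $\xi$ be the point defined by $k\subset\ok$, so that $a(\xi^{(t)})=a^{q^t}$ for $a\in k$. Let $S$ consist of $\infty$ and the places at which, locally, $r\notin I$ or $r_0\notin A$.

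Choose a point $\overline\infty$ above $\infty$. Lang's theorem for the Jacobian gives a divisor $W$ of degree zero and a function $f$ with $\dv f=W^{(1)}-W+\xi-\overline\infty$. Moving $W$ in its class, we may assume that it avoids the points above $S$. For $d\mid N$, the function $F_N:=ff^{(1)}\cdots f^{(N-1)}$ has divisor $W^{(N)}-W+\sum_{0\le j<N}\xi^{(j)}-(N/d)\infty$.

The space $I_{N+i}$ is the Riemann-Roch space of a divisor $D+(N/d)\infty$. For large $N$ its dimension is $N+i'$, where $i'=\deg D+1-g$. We seek a differential $\eta_N\ne0$ with
\[
\dv\eta_N\ge D+(N/d)\infty-\sum_{j=0}^{N+i'}\xi^{(j)}.
\]
For $\lambda_N:=F_N\eta_N$ this condition reads $\dv\lambda_N\ge D_1+D_2^{(N)}$, where $D_1,D_2$ are independent of $N$ and have total degree $g-2$.

Choose $(K,\nu)$ so that the points of $D_2$ are rational over $K$, and fix a class modulo $\nu$. Over the fraction field of the $K$-sums on this class, the embedding $\beta\mapsto(\beta^{q^N})$ carries $D_2$ to a divisor $D_2^*$. By Riemann-Roch there is a non-zero differential with divisor at least $D_1+D_2^*$. It is defined over a finitely generated subring, and so specializes to a solution $\lambda_N\neq0$ for all large $N$. At any fixed point, the poles of the $\lambda_N$ have bounded order and their Laurent coefficients are Frobenius sequences.

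By degree, $\eta_N$ has a pole at some $\xi^{(j)}$. The non-zero polynomial $\sum_j\res_{\xi^{(j)}}(\eta_N)X^{q^j}$ has degree at most $\#I_{N+i}$, and it vanishes on $I_{N+i}$ by the residue theorem. Hence it is $\mu_N\varepsilon_N(X)$, with $\mu_N=\res_\xi\eta_N\ne0$. For large $N$ the residue theorem now gives
\[
\mu_N\varepsilon_N(r)=-\sum_{v\in S\smallsetminus\infty}\,\sum_{P\mid v}\res_P\frac{r\lambda_N}{F_N},\qquad
\mu_N\varepsilon_N(a_N)=-\sum_{P\mid\infty}\res_P\frac{r\lambda_N}{\varpi^{N/d}F_N}.
\]
The function $F_d$ is a unit above each finite $v\in S$. For any $t$, Lang's theorem in the connected group $(\mathcal O_v/v^t\otimes\ok)^\times$ gives $F_d=y/y^{(d)}$, whence $1/F_N\equiv y^{(N)}/y\bmod v^t$. The same holds at $\infty$ with $\varpi F_d$ in place of $F_d$. Thus both displayed quantities are Frobenius sequences.

Finally put $\omega_N:=\prod_{t_0\le t<N}f^{(t)}(\xi)$, with $t_0$ so large that all factors are finite and non-zero. For fixed $j$, the ratio $\omega_N/\omega_{N-j}$ is a unit Frobenius sequence. Since $f^{(t)}(\xi^{(j)})=f^{(t-j)}(\xi)^{q^j}$ and the pole of $\eta_N$ at $\xi^{(j)}$ is at most simple, $\omega_N^{q^j}\res_{\xi^{(j)}}\eta_N$ is a Frobenius sequence. In particular $\omega_N\mu_N$ is a unit. This proves (a)--(c) with $1/\omega_N$ in place of $\pi_N$. The case $I=A$, $i=0$, $r=r_0$ shows that $\omega_N\pi_N$ is a unit, and the proposition follows.
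\end{proof}

\subsection{The Difference System}

Fix $\ell$ and put $B:=B_0\cup B_1\cup B'$. Every $(x,I)\in B$ has $x\notin I$. By \eqref{E:trans} we may assume that the members of $B_1$ have the form $(1,\ff\fa^{-1})$ with $\fa\in\cI$ integral.

Put $\alpha_j:=x_j/b$ for $j\le n$, where $b\in A$ is so divisible that $x_i=\lambda_i(\alpha)$ for affine forms $\lambda_i\in k+\sum_j AY_j$ in $Y=(Y_1,\dots,Y_n)$. The linear parts of $\lambda_1,\dots,\lambda_m$ are non-zero and pairwise non-proportional. For $\tau\in B'$ as in \eqref{E:irr}, put $x_\tau(Y):=c(\lambda_i(Y)+r)$. For rational $\tau=(r,I)$, put $x_\tau(Y):=r$. In both cases $\tau=(x_\tau(\alpha),I)$, and the coefficients of the $Y_j$ lie in $I$. For a fixed large integer $i_0$, define
\[
\Pi_{\tau,N}(Y,X):=\prod_{\substack{a\in I_+\\ \deg a<N+i_0+\deg I}}\Bigl(1+\frac{x_\tau(Y)+X}a\Bigr),\qquad
u_N(X):=\pi_Ne_{A,N}(X).
\]
Polynomials in one variable are applied to vectors coordinatewise.

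For admissible $(K,\nu)$, let $\cL_K$ be the field of sequences, indexed by the multiples of $\nu$, generated by the constants in $K$ and the $(\beta^{q^N})$, $\beta\in K$. Let $\sigma$ be the shift $N\mapsto N+\nu$.

\begin{proposition}\label{P:sys}
There is an admissible $(K,\nu)$ with all $\alpha_j\in K$ and $\sigma\pi/\pi\in\cL_K$, together with an additive polynomial $\varphi$ over $\cL_K$ and $\Phi_\tau\in\cL_K[T_1,\dots,T_n,X]$, $\tau\in B$, such that for all large multiples $N$ of $\nu$,
\begin{align*}
u_{N+\nu}(X)&=\varphi_N(u_N(X)),\\
\Pi_{\tau,N+\nu}(Y,X)&\equiv\Phi_{\tau,N}(u_N(Y),\pi_NX)\,\Pi_{\tau,N}(Y,X)\pmod{X^{\ell+1}}.
\end{align*}
\end{proposition}

\begin{proof}
Choose a multiple $\nu_0$ of $d$ such that $U$ contains $\varpi^{\nu_0/d}$ and all $y$ with $\deg(y-1)<-\nu_0$. It suffices to find such identities for the step $\nu_0$, valid for large $N$ divisible by $\nu_0$, with Frobenius sequences as coefficients. Indeed, one pair $(K,\nu)$ with $\nu_0\mid\nu$ then serves for these finitely many sequences and all their shifts, and we compose $\nu/\nu_0$ steps.

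Proposition~\ref{P:sol}(a) covers $\pi_N/\pi_{N+\nu_0}$. If $b\in I$ and $\deg b\le i$, then $e_{I,N+i}(bX)$ vanishes on $A_N$. So
\begin{equation}\label{E:R}
\pi_Ne_{I,N+i}(bX)=R_N(u_N(X))
\end{equation}
for an $\Fq$-linear polynomial $R_N$ of bounded degree. Replace $X$ by $X/\pi_N$ and solve recursively for the coefficients of $R_N$. By Proposition~\ref{P:sol}(c) they are Frobenius sequences. The case $I=A$, $b=1$, $i=\nu_0$ gives the equation for $u_N$.

For $\tau=(x,I)$, put $i:=i_0+\deg I-\nu_0$. The set $\{y\in U:i+\nu_0\le\deg y<i+2\nu_0\}$ is a finite disjoint union of balls $\deg(y-r)<i$ with $r\in k$. After multiplication by $\varpi^{-N/d}$, each ball meets $I$ in a coset $a_N+I_{N+i}$. Thus $\Pi_{\tau,N+\nu_0}/\Pi_{\tau,N}$ is a product of a fixed number of factors
\[
1+\frac{\pi_Ne_{I,N+i}(x_\tau(Y)+X)}{\pi_Ne_{I,N+i}(a_N)}.
\]
As $i_0$ is large, additivity, \eqref{E:R} and Proposition~\ref{P:sol} put each factor in the required form.
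\end{proof}

We fix these data, and $N$ now runs over large multiples of $\nu$. Write
\[
\Pi_{\tau,N}(\alpha,X)=g_{\tau,N}H_{\tau,N}(X),\qquad H_\tau=1+h_{\tau,1}X+h_{\tau,2}X^2+\cdots,
\]
and let $v_j$ be the sequence $u_N(\alpha_j)$. Our object of study is the list
\begin{equation}\label{E:list}
v_1,\dots,v_n;\qquad\pi;\qquad g_\tau\ \ (\tau\in B_0\cup B');\qquad h_{\tau,j}\ \ (\tau\in B_1\cup B',\ 1\le j\le\ell).
\end{equation}
Order the $h_{\tau,j}$ by increasing $j$. By Proposition~\ref{P:sys}, $\sigma$ sends each member of the list into the field generated over $\cL_K$ by that member and its predecessors. The limits are given by
\begin{equation}\label{E:lim}
v_j\to\frac{\be(\alpha_j)}{\be(r_0)},\qquad\pi\to\frac{\tpi}{\be(r_0)},\qquad
g_\tau H_\tau(X)\to\frac1{(x+X)\Gamma(x+X;I)}.
\end{equation}

\subsection{Tame Series}

Let $F\subset\C$ be a field containing $K$. For a finite-dimensional $\Fq$-subspace $V\subset F$ containing $1$, let $V^j$ be the span of the $j$-fold products from $V$, with $V^0=\Fq$. Put
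\[
\cT_V:=\Bigl\{\sum_{j\ge0}a_jz^j:a_j\in V^j\Bigr\}.
\]
This is a $z$-adically closed ring, stable under $\sigma\colon z\mapsto z^{q^\nu}$. Its elements satisfy a uniform bound $\abs{a_j}\le c^j$.

We call $f\in F(\!(z)\!)$ \emph{tame over $F$} if $z^tf\in\cT_V$ for some $t$ and $V$. A tame series of positive order lies in $\cT_V$ for a larger $V$. Using the geometric series, we see that the tame series form a field. We identify a convergent series $f$ with the sequence $f(z_N)$, so that the two meanings of $\sigma$ agree. Then $\cL_K$ is a finite extension of $K(z)$ consisting of series tame over $K$.

\emph{Height} will mean the logarithmic Weil height on $K$.

\begin{proposition}\label{P:tame}
The sequences \eqref{E:list} take values in $K$ of height $O(Nq^N)$. They are tame over the field generated by $K$ and their limits.
\end{proposition}

\begin{proof}
Each term is a coefficient of a product of $O(q^N)$ factors of degree at most one, whose coefficients have height $O(N)$. This gives the first assertion.

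The polynomials $u_N$ converge coefficientwise to a series with non-zero linear term, so $\varphi_N(T)\to T$. Hence $\varphi(T)=T+\psi(T)$, where the coefficients of $\psi$ are tame and vanish at $z=0$. Let $y:=\lim v_j$, and choose $V$ so that $\cT_V$ contains $\psi(y)$ and the coefficients of $\psi$. The map $f\mapsto\sigma f-\psi(y)-\psi(f)$ is a $z$-adic contraction of $\{f\in\cT_V:f(0)=0\}$. Its fixed point satisfies $\sigma(y+f)=\varphi(y+f)$. The differences $\delta_N:=u_N(\alpha_j)-y-f(z_N)$ tend to $0$ and satisfy $\delta_{N+\nu}=\delta_N+\psi_N(\delta_N)$. So $\abs{\delta_N}$ is eventually constant, hence zero, and $v_j=y+f$.

Now let $P$ be $\pi$, then $g_\tau$, then $H_\tau\bmod X^{\ell+1}$. In each case $b:=\sigma P/P$ is already known to have tame coefficients. It tends to $1$, so $b\equiv1\bmod z$ and its coefficients lie in some $\cT_V$. The same is then true of $\prod_{t\ge0}\sigma^tb$, and $P=(\lim P)/\prod_{t\ge0}\sigma^tb$.
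\end{proof}

\section{Independence of the Partial Products}\label{S:fun}

Let $\cH$ be the field of convergent Laurent series whose values at $z_N$ are algebraic for large $N$. It contains $\cL:=\ok\cL_K$ and the list \eqref{E:list}, and its $\sigma$-invariants are $\ok$. In this section we prove that the list is algebraically independent over $\cL$.

\subsection{Reduction Modulo Large Primes}

A relation between sequences persists when we enlarge $(K,\nu)$ and pass to the corresponding subsequence. In this subsection we may therefore assume that $K$ contains the class field of $G$, the values $[\fb]$, and any finite set of constants.

Each $\rho\in\Aut(K/k)$ is the Frobenius element of infinitely many primes $\fP$ of $K$. This is Chebotarev's theorem, since a purely inseparable extension changes neither primes nor residue fields. We write $\fp$ for the prime of $A$ below $\fP$. Its class in $G$ and its degree $\delta(\rho)$ modulo $\nu$ depend only on $\rho$. The resulting map $\Aut(K/k)\to G$ is onto, and by class field theory it carries the decomposition group of $K\subset\C$ onto $\Sigma$.

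\begin{lemma}\label{L:red}
Given $f\in\cL_K$ and $\rho$, there is a sequence $f^\rho_M\in K$, defined for large $M\equiv-\delta(\rho)\bmod\nu$, with the following properties.
\begin{enumerate}
\item[(a)] For fixed $M$, we have $f_{M+\deg\fp}\equiv f^\rho_M\bmod\fP$ for almost all $\fP$ with Frobenius element $\rho$.
\item[(b)] If $f\ne0$, then $f_M^\rho\ne0$ for large $M$.
\item[(c)] The limit of $f^\rho_M$ in $\mathbb P^1(\C)$ exists. It is unchanged if $\rho$ is replaced by $\iota\rho$, with $\iota$ in the decomposition group.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $f_N=\sum c_i\beta_i^{q^N}$, where we may take the $\beta_i$ linearly independent over $\FF_{q^\nu}$. Put $f^\rho_M:=\sum c_i(\rho\beta_i)^{q^M}$. Then (a) is clear. Write $\rho\beta_i=b_i(\zeta)$ with $b_i\in\FF_{q^\nu}(\!(z)\!)$, and put $E:=\sum c_ib_i^{(-\delta(\rho))}$, the twist acting on coefficients. On the respective progressions,
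\[
f^\rho_M=E(\zeta^{q^M}),\qquad f^{\iota\rho}_M=E((\iota\zeta)^{q^M}).
\]
If $f\neq0$, the Moore determinant shows that $E\ne0$. This gives (b) and (c). In general, write $f$ as a quotient of two such sums and take the quotient of the two series $E$.
\end{proof}

\begin{lemma}\label{L:mult}
If $\pi^{m_0}\prod_{\tau\in B_0}g_\tau^{m_\tau}\in\cL$ with integer exponents, then all exponents are zero.
\end{lemma}

\begin{proof}
Fix $\rho$ and a large $M\equiv-\delta(\rho)$. Take $\fP$ with Frobenius element $\rho$ and with $\deg\fp$ large in terms of $M$, and put $N:=M+\deg\fp$. By Lemma~\ref{L:red}, the $N$-th term of the product is a unit at $\fP$.

Up to a factor independent of $N$, the number $g_{\tau,N}$ for $\tau=(r,I)$ is the product of the elements of $(r+I)_+$ of degree less than $N+i_0+\deg I$, divided by the same product for $I_+$. By degree, none of these elements is divisible by $\fp^2$. By \eqref{E:act}, counting those divisible by $\fp$ gives $\ord_\fp g_{\tau,N}=\br{\fp^{-1}\tau}$. The size required of $M$ is independent of $\fp$, because $\fp^{-1}\tau$ lies in one of finitely many classes. Similarly $\pi_N=\prod_{0\ne a\in A_N}a\big/\prod_{a\in A_N}(r_0+a)$ has order $-1$ at $\fp$.

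As $\rho$ is arbitrary, $\sum m_\tau\St(\tau)=m_0$. The choice of $B_0$ finishes the proof.
\end{proof}

For $\tau=(x,I)\in B$ and $s\ge1$, let $p_{\tau,s}$ be the sequence $\sum(a+x)^{-s}$, with $a$ running over the same range as in $\Pi_{\tau,N}$.

\begin{lemma}\label{L:add}
If $\sum_{\tau\in B_1}c_\tau p_{\tau,s}\in\ok+\pi^s\cL$ with $c_\tau\in\ok$, then all $c_\tau$ are zero.
\end{lemma}

\begin{proof}
For $D\colon G\to\ok$, let $S_N(s,D)$ be the part of $L(s,D)$ with $\deg\fb<N+i_0+\deg\ff$. If $\tau=(1,\ff\fa^{-1})$, then $a\mapsto a\fa$ is a bijection from $(1+\ff\fa^{-1})_+$ to the set of integral ideals in the class of $\fa$, and $[a\fa]=a[\fa]$. Up to an additive constant, the given sum is therefore $S_N(s,D)$, where $D(\fa)=c_\tau[\fa]^s$ and $D$ vanishes on the omitted classes. It is enough to prove that $D$ is invariant under $\Sigma$.

Let $D_0$ be the characteristic function of $\Sigma$. Taking logarithmic derivatives gives $S_N(1,D_0)=1/e_{\ff,N+i_0+\deg\ff}(1)$. It also shows that for each translate $D_0'$ of $D_0$, the number $L(1,D_0')$ has the form $[\fa]^{-1}/e_{\ff\fa^{-1}}(1)$ and so is non-zero. By Proposition~\ref{P:sol}(a), after enlarging $(K,\nu)$ the hypothesis becomes
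\begin{equation}\label{E:hyp}
S_N(s,D)=\kappa+f_N\,S_N(1,D_0)^s,\qquad\kappa\in K,\quad f\in\cL_K.
\end{equation}

Put $D^\rho(\fb):=D(\fp\fb)$. Note that $[\fb]$ generates $\fb$ in the integral closure of $A$ in $K$. Separating the ideals divisible by $\fp$, we find for fixed $M$ and almost all $\fP$
\[
[\fp]^sS_{M+\deg\fp}(s,D)\equiv S_M(s,D^\rho)\pmod\fP,
\]
and likewise for $D_0$. Multiply \eqref{E:hyp} by $[\fp]^s$ and reduce. The constant $\kappa$ disappears. The resulting congruence holds for infinitely many $\fP$, so it is an equality:
\[
S_M(s,D^\rho)=f^\rho_M\,S_M(1,D_0^\rho)^s.
\]
Let $M\to\infty$. For $\iota$ in the decomposition group we have $D_0^{\iota\rho}=D_0^\rho$, so Lemma~\ref{L:red}(c) gives $L(s,(D^\iota-D)^\rho)=0$ for every $\rho$. This says that $D^\iota-D$ is annihilated by the element $\sum_\fb[\fb]^{-s}\fb$ of the group algebra $\C[G]$. That element is $1$ plus an element of norm less than $1$, since $\abs{[\fb]}=\abs\fb$, and so it is invertible. Hence $D^\iota=D$.
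\end{proof}

\subsection{The Exponential Coordinates}

The stabilizer argument in the next proof is borrowed from proofs of Manin-Mumford type \cite{Hindry}. Fix a non-constant $\theta\in A$.

\begin{proposition}\label{P:exp}
The sequences $v_1,\dots,v_n$ are algebraically independent over $\cL$.
\end{proposition}

\begin{proof}
Suppose not. Passing to a minimal dependent subset, we may assume that the relations are generated by one irreducible $P\in\cL[T_1,\dots,T_n]$. Then $P$ divides $P^\sigma(\varphi(T))$. For $N\ge N_0$, the polynomials $\widetilde P_N(Y):=P_N(u_N(Y))$ are therefore non-zero and satisfy $\widetilde P_N\mid\widetilde P_{N+\nu}$. They have degree $O(q^N)$, vanish at $\alpha$, and are invariant under translation by $(A_N)^n$. Let $Z$ be an irreducible component through $\alpha$ of $\widetilde P_{N_0}=0$.

A. We show that $Z$ is a hyperplane with rational direction. Its translates by $(A_N)^n$ are components of $\widetilde P_N=0$, so there are $O(q^N)$ of them. Hence the identity component $S$ of its stabilizer in $\Ga^n$ has $\gg q^{N(n-1)}$ points in $(A_N)^n$. A fixed variety of dimension $t$ has $O(q^{Nt})$ points in this grid. So $\dim S=n-1$ and $Z=\alpha+S$.

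Some non-zero additive polynomial vanishes on $S$. Its top homogeneous part is a power of a linear form $\lambda$, and its other terms have at most $1/p$ times that degree. Thus the points of both $S$ and $\theta S$ in $(A_N)^n$ lie in a group
\[
\{Y\in(A_N)^n:\abs{\lambda(Y)}\le cq^{N/p}\},
\]
which has order $O(q^{N(n-1)+N/p})$. Each of $S$ and $\theta S$ has $\gg q^{N(n-1)}$ such points, so $S\cap\theta S$ has $\gg q^{N(n-1)-N/p}$. This forces $\dim(S\cap\theta S)=n-1$, that is, $S=\theta S$. As the powers of $\theta$ are Zariski dense, $S$ is a linear subspace. The same count shows that it is spanned by points of $A^n$. So $S$ has an equation $\sum b_jY_j=0$ with $b_j\in A$, and we may suppose $b_1\ne0$.

B. Distinct classes $r\in k/A$ give Frobenius sequences $u_N(r)$ with distinct limits. After enlarging $(K,\nu)$, we can therefore choose $r_2,\dots,r_n\in k$ so that the polynomial $P_N(T,u_N(r_2),\dots,u_N(r_n))$ has coefficients in $\cL$ and is non-zero. There is a point $(y,r_2,\dots,r_n)\in Z$, and $y\in K\smallsetminus k$ because $1,\alpha_1,\dots,\alpha_n$ are linearly independent over $k$. Thus $u_N(y)$ satisfies a non-trivial equation whose coefficients are $K$-sums. We may assume that these have their constants in $K$.

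Fix $N_1$ at which the leading coefficient does not vanish. For almost every $\fP$, all coefficients are $\fP$-integral, and the leading one is a unit at $N_1$ and periodic modulo $\fP$. So
\[
u_N(y)=\prod_{a\in A_N}\frac{y+a}{r_0+a}
\]
is $\fP$-integral for infinitely many $N$. We may also assume that $y$ and $r_0$ are $\fP$-integral.

Suppose that $y$ is not in the completion $A_\fp\subset K_\fP$, and normalize $\ord$ by $\ord\fp=1$. Then $\ord(y+a)$ attains a finite maximum $\mu$ at some $a_0\in A_\fp$, and $\ord(y+a)=\min(\ord(a-a_0),\mu)$ on $A_\fp$. On the other hand $\ord(r_0+a)\ge\min(\ord(a+r_0),t)$, where we take an integer $t>\mu$. Summing over $A_N$, we get $\ord u_N(y)<0$ as soon as $A_N$ maps onto $A/\fp^t$. This is impossible.

Hence $y\in A_\fp$ for almost all $\fP$. As $k_\fp/k$ is separable, $k(y)/k$ is a separable extension in which almost all primes split completely. So $y\in k$, a contradiction.
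\end{proof}

\subsection{The Full System}

We need a difference version of Kolchin's theorem \cite{Kolchin}. We include the proof because $\sigma$ is not surjective and our fields are not perfect.

\begin{lemma}\label{L:kol}
Let $\cM\subset\cH$ be a $\sigma$-stable field containing $\ok$, and let $\cG$ be a connected commutative affine algebraic group over $\ok$. Suppose that $y\in\cG(\cH)$, that $b:=\sigma(y)y^{-1}\in\cG(\cM)$, and that $\trdeg_\cM\cM(y)<\dim\cG$. Then $\chi(y)\in\cM$ for some non-trivial homomorphism $\chi$ from $\cG$ to $\Gm$ or $\Ga$.
\end{lemma}

\begin{proof}
Let $J\subset\cM[\cG]$ be the ideal of $y$, defining a subscheme $Z$. If $P\in J$, then $P^\sigma(bT)\in J$. So the ideal of $y^{-1}Z_\cH$ in $\cH\otimes\ok[\cG]$ is $\sigma$-stable. With respect to a basis of $\ok[\cG]$, this ideal is spanned by its elements $v$ of minimal support having a coefficient $1$. For these, $\sigma v-v$ has smaller support and so vanishes. Thus $y^{-1}Z_\cH=S_\cH$ for a subscheme $S$ defined over $\ok$.

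If $t\in S(\ok)$, then $yt\in Z$, so $Zt\subset Z$ and $St\subset S$. Hence $S_{\mathrm{red}}$ is a closed submonoid, and therefore a subgroup. It is proper by dimension, so some non-trivial $\chi$ kills it. Replacing $\chi$ by a $p^i$-th power, we may assume that $\chi$ is constant on the scheme $S$. Then $1$ and $\chi$ are linearly dependent in $\cH\otimes_\cM\cM[Z]$, hence in $\cM[Z]$.
\end{proof}

\begin{theorem}\label{T:fun}
The sequences \eqref{E:list} are algebraically independent over $\cL$.
\end{theorem}

\begin{proof}
Put $\cM:=\cL(v_1,\dots,v_n)$. By Proposition~\ref{P:exp}, an identity in $\cM$ is an identity of rational functions. For large $N$ we may therefore evaluate its coefficients at $N$ and replace $v$ by $u_N(Y)$. We also need the following observation.

\smallskip
$(*)$ \emph{Given $\tau\in B'$ and finitely many hypersurfaces, there are two hyperplanes, not among them and differing by a translation from $A^n$, with this property. For large $N$, the first is a simple zero of $\Pi_{\tau,N}(Y,0)$ and a zero of no other $\Pi_{\tau',N}(Y,0)$, while the second is a zero of none.}
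\smallskip

Indeed, for $\tau$ as in \eqref{E:irr}, the zeros are the hyperplanes $\lambda_i(Y)+r+b=0$ with $b\in A$ and $cb\in U$. Such a hyperplane determines $i$, $r$ and the class of $c$. Translations from $A^n$ move $b$ through a coset of a non-zero ideal. This coset contains infinitely many $b'$ with $c_0b'\in U$, where $c_0$ is the omitted class.

A. Suppose that $\pi$ and the $g_\tau$ are algebraically dependent over $\cM$. Lemma~\ref{L:kol} gives a non-trivial relation $\pi^{m_0}\prod g_\tau^{m_\tau}=f(v)$ with $f\in\cL(T)^\times$. Hence
\[
(\sigma\pi/\pi)^{m_0}\prod\Phi_\tau(T,0)^{m_\tau}=f^\sigma(\varphi(T))/f(T).
\]
Substituting $T=u_N(Y)$ and telescoping, we find a fixed $R\in\ok(Y)^\times$ with
\[
\pi_N^{m_0}\prod\Pi_{\tau,N}(Y,0)^{m_\tau}=R(Y)\,f_N(u_N(Y)).
\]
The last factor is invariant under $(A_N)^n$. Comparing orders along the two hyperplanes of $(*)$ gives $m_\tau=0$ for $\tau\in B'$. The left side is now independent of $Y$. So $R$ is invariant under $A^n$, hence constant, and $f\in\cL$. This contradicts Lemma~\ref{L:mult}.

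B. Let $\cM'$ be the field generated over $\cM$ by $\pi$ and these $g_\tau$, and suppose that the $h_{\tau,j}$ are dependent over $\cM'$. We apply Lemma~\ref{L:kol} to a power of the group $\Lambda$ of series $H=1+h_1X+\cdots$ modulo $X^{\ell+1}$.

Define $p_s(H)$ by $XH'/H=\sum(-1)^{s-1}p_sX^s$. Then $p_s$ is a homomorphism to $\Ga$, isobaric of weight $s$, and equal to $\pm sh_s$ plus a polynomial in the earlier $h_j$. So the homomorphism $(p_s)_{p\nmid s,\,s\le\ell}$ onto a power of $\Ga$ has a section as a map of varieties. Its kernel consists of the series in $X^p$, which are $p$-th powers. Every homomorphism $\Lambda\to\Ga$ kills these, and is therefore an additive polynomial in the $p_s$ with $p\nmid s$. There are no non-trivial homomorphisms to $\Gm$.

We have $p_s(H_\tau)=p_{\tau,s}$ and $p_{\tau,s}^p=p_{\tau,ps}$. Thus some non-trivial finite sum $E=\sum_{\tau,s}c_{\tau,s}p_{\tau,s}$, with $c_{\tau,s}\in\ok$, lies in $\cM'$. By Proposition~\ref{P:sys} and isobarity, $\sigma p_{\tau,s}-p_{\tau,s}\in\pi^s\cM$ for the terms which occur. By part A, we can expand $E$ as an iterated Laurent series over $\cM$ in $\pi$ and the $g_\tau$, and $\sigma$ preserves the line spanned by each monomial. Choose $s$ for which the $c_\tau:=c_{\tau,s}$ are not all zero, and let $f(v)$ be the coefficient of $\pi^s$ in $E$. Comparing coefficients in $\sigma E-E$ shows that
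\[
\sum_\tau c_\tau p_{\tau,s}-\pi^sf(v)
\]
is fixed by $\sigma$, and so lies in $\ok$. Substituting and telescoping as before, we obtain
\[
\sum_\tau c_\tau\sum_a(a+x_\tau(Y))^{-s}=R(Y)+\pi_N^sf_N(u_N(Y))
\]
for a fixed $R\in\ok(Y)$. Comparing poles along the hyperplanes of $(*)$ gives $c_\tau=0$ for $\tau\in B'$. Again $R$ is constant and $f\in\cL$. This contradicts Lemma~\ref{L:add}.
\end{proof}

\section{Algebraic Independence Results}\label{S:ind}

\subsection{A Criterion for Triangular Mahler Systems}

\begin{theorem}\label{T:crit}
Let $(K,\nu)$ be admissible, and let $f_1,\dots,f_s$ be tame over a field $F\supset K$ and algebraically independent over $\cL_K$. Suppose that $\sigma f_i\in\cL_K(f_1,\dots,f_i)$ for each $i$, and that for large $N$ the value $f_i(z_N)$ lies in $K$ and has height $O(Nq^N)$. Then $\trdeg_kF\ge s$.
\end{theorem}

\begin{proof}
Assume the contrary, so that $\trdeg_{\Fq}F\le s$. Then $\dim V^j=O(j^s)$ for every $V$.

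Choose a basis $1,w_2,\dots,w_t$ of $\cL_K$ over $\Fq(\theta,z)$, scaled so that its $\Fq[\theta,z]$-span is a ring $R_0$. After multiplying the $w_j$ and the $f_i$ by a power of $z$, we may assume that they lie in one $\cT_V$, with $\theta\in V$. Put $R_i:=R_0[f_1,\dots,f_i]$, and let $\cK_i$ be its fraction field, which is $\sigma$-stable. The \emph{degree} of $E\in R_i$ is the least total degree of a polynomial over $\Fq$ expressing it in $\theta,z,w_2,\dots,w_t,f_1,\dots,f_i$. If $E=\sum a_jz^j$ has degree at most $D$, then $a_j\in V^{j+D}$, and so
\begin{equation}\label{E:coef}
\log\abs{a_jz_N^j}\le c_1D-c_2jq^N
\end{equation}
for large $N$. Also $E(z_N)$ has height $O(DNq^N)$. We recall Liouville's inequality: $-\log\abs y$ is at most a constant times the height of $y\in K^\times$.

\emph{Step 1: for each large $N$, some non-zero $E\in R_s$ of degree at most $N^{2s+3}$ vanishes at $z_N$.}

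Consider polynomials over $\Fq$ of degree at most $M$ in $\theta$ and at most $\delta:=N^{2s}$ in each of $z,f_1,\dots,f_s$. They form a subspace of $R_s$ of dimension greater than $M\delta^{s+1}$. The coefficient of $z^j$ lies in $V^{j+M}$, so vanishing to order $M$ at $z=0$ imposes $O(M^{s+1})$ linear conditions. There is thus a solution $E\ne0$ with $M=\lfloor c\delta^{1+1/s}\rfloor=\lfloor c\delta N^2\rfloor$, for a small constant $c>0$. By \eqref{E:coef}, $\log\abs{E(z_N)}\le-\frac12c_2Mq^N$. The height of $E(z_N)$ is $O(M+\delta Nq^N)=O(Mq^N/N)$. Liouville's inequality gives $E(z_N)=0$.

\emph{Step 2: fix $C\geq1$, and call $N$ exceptional if some $E\in R_s$ of degree at most $N^C$ has $E(z_N)=0$ and $E(z_{N-\nu})\ne0$. The exceptional $N$ have density zero.}

Let $N\in[x,2x]$ be exceptional, with $x$ large, and put $D:=\lfloor N^C\rfloor$. By Liouville's inequality at $z_{N-\nu}$, some term of $E$ satisfies $\log\abs{a_jz_{N-\nu}^j}\ge-O(DNq^N)$. By \eqref{E:coef} its index is $O(DN)$, so a lower bound of the same shape holds for $\abs{a_jz_N^j}$. Consequently the largest terms of $E(z_N)$ also have index $O(DN)$. There are at least two of them, since $E(z_N)=0$. With $\Delta:=\lceil x^{C+2}\rceil$, we obtain non-zero elements
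\[
a_N,b_N\in V^\Delta,\qquad\abs{a_N/b_N}=\abs\zeta^{t_Nq^N},\qquad 1\le t_N\le\Delta.
\]

Put $L:=\Delta^{s+1}$. Suppose that $[x,2x]$ contains exceptional $N_0<\dots<N_s$ with $q^{N_{i+1}-N_i}>(s+1)L\Delta$. The $(L+1)^{s+1}$ products
\[
\prod_{i=0}^sa_{N_i}^{l_i}b_{N_i}^{L-l_i},\qquad0\le l_i\le L,
\]
then have distinct absolute values, so they are linearly independent over $\Fq$. But they lie in $V^{(s+1)L\Delta}$, which has dimension $O(L^s\Delta^s)=O(L^{s+1}/\Delta)$. This is impossible. Hence $[x,2x]$ contains only $O(\log x)$ exceptional integers.

\emph{Step 3: for every $i$ and $C$, the set of $N$ such that some non-zero $E\in R_i$ of degree at most $N^C$ vanishes at $z_N$ has density zero.}

For $i=s$ this contradicts Step~1 and proves the theorem. We use induction on $i$.

If $E\in R_0$, then $E$ divides its norm, a non-zero polynomial $\sum c_j(\theta)z^j$ of degree $O(N^C)$. For large $N$ the non-zero terms $c_j(\theta)z_N^j$ have distinct absolute values. So $E(z_N)\ne0$.

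Let $i\ge1$, and put $R:=R_{i-1}$. Discarding a set of density zero, we may assume that $N$ is not exceptional for $2C+1$, and that no non-zero element of $R$ of degree at most $N^{2C+1}$ vanishes at $z_N$ or $z_{N-\nu}$. Suppose that $E=P(f_i)\ne0$ has degree $D\le N^C$ and vanishes at $z_N$. Here $P\in R[T]$, and its leading coefficient $a$ does not vanish at $z_N$.

We first make $P$ irreducible. Let $R_{\le j}$ be the set of elements of degree at most $j$. The graded domain $\mathcal R:=\bigoplus_jR_{\le j}W^j$ is finitely generated over $\Fq$, so some non-zero element multiplies its normalization into it. Let $bW^{j_0}$ be a non-zero homogeneous component of such an element. If $Q$ is a monic factor of $P$ over $\cK_{i-1}$, then the coefficients of $aW^DQ$ are integral over $\mathcal R$, by Gauss's lemma at each valuation ring containing $\mathcal R$. Hence $baQ$ has coefficients in $R_{\le D+j_0}$. Since $a(z_N)\ne0$, one of the irreducible factors $Q$ gives an element $baQ(f_i)$ vanishing at $z_N$. So we may assume that $P$ is irreducible over $\cK_{i-1}$, now with $D=O(N^C)$.

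Fix $0\ne g\in R_i$ such that $g\sigma(y)\in R_i$ for each generator $y$. Then $g^D\sigma E=P_1(f_i)$ lies in $R_i$ and has degree $O(D)$. It vanishes at $z_{N-\nu}$ because $E(z_N)=0$. So does $E$, because $N$ is not exceptional. The resultant of $P$ and $P_1$ is thus an element of $R$ of degree $O(D^2)$ vanishing at $z_{N-\nu}$. It must be zero, and so $P\mid P_1$ in $\cK_{i-1}[T]$.

Let $J:=R_i\cap E\,\cK_{i-1}[f_i]$. For $E'\in J$, division gives $a^jE'\in ER_i$ for some $j$. Therefore all of $J$ vanishes at $z_N$. Applying $\sigma$ to the same relation and using $P\mid P_1$, we also get $g^{j'}\sigma E'\in J$ for some $j'$. For large $N$, the fixed series $g$ vanishes at none of $z_N,z_{N+\nu},\dots$. By induction, all of $J$ vanishes at each of these points. Thus $E=0$, a contradiction.
\end{proof}

\subsection{Proofs of Results}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $s$ be the length of the list \eqref{E:list}, which is also the number of quantities in (a). By Propositions~\ref{P:sys} and \ref{P:tame} and Theorem~\ref{T:fun}, the list satisfies the hypotheses of Theorem~\ref{T:crit}, with $F$ generated over $K$ by its limits. So $\trdeg_kF\ge s$. By \eqref{E:lim}, these limits are algebraic over the field generated by the quantities in (a). This proves (a).

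The first assertion of (b) was proved in Section~\ref{S:dist}. By \eqref{E:refl}, the $\be(x_i)$ lie in the field of (b). The formula follows, since $\#B_0=\#B_1=(w-1)h$ and $\#B'=(w-1)m\abs\ff$.
\end{proof}

In the classical case every rational pair is equivalent to some $(r,A)$, and this gives Corollary~\ref{C:rat}.

\begin{proof}[Proof of Corollary~\ref{C:one}]
Suppose that $x\in k$, and let $\ff$ be the order of $\tau=(x,I)$. We can put $\tau$ in $B_1$. The function $\St(\tau)$ is integer-valued with mean $1/w$, so it is not constant, and we can put $\tau$ in $B_0$ as well.

If $x\notin k$, write $x=cx_1$ with $0\neq c\in I$, take $\ff\subset cI^{-1}$, and omit from $B'$ a class other than that of $c$. By \eqref{E:mult}, $\Gamma(x+X;I)$ is the product of the expansions at certain distinct members of $B'$, a constant made from values at rational pairs, and a series with algebraic coefficients. If $\tau$ is one of these members, we can exchange $\Gamma_0(\tau),\gamma_1(\tau),\dots$ successively for $\Gamma_0(x,I),\gamma_1(x,I),\dots$ in the transcendence basis.
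\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:lin}]
Choose $\cX$ to cover the $y_i$, and fix $\ell$. The field $F_\ell$ of Proposition~\ref{P:der} contains $\tpi$ and the $\gamma_j(y_i,A)$, $j\le\ell$. Up to a factor in $F_\ell^\times$, each $\Gamma(y_i)$ is a monomial with rational exponents in the $\Gamma_0(\tau)$, $\tau\in B_0\cup B'$. These numbers are algebraically independent over $F_\ell$. We claim that the monomials are non-trivial and pairwise distinct.

For rational $y$, the exponents on $B'$ vanish, and those on $B_0$ record $\St(y,A)$ modulo constants. This function is integer-valued with mean $1/(q-1)$. So it is not constant, and it is determined by its class modulo constants.

For $y=cx_i+r$ with $0\ne c\in A$ and $r\in k$, we read off the exponents on $B'$ from \eqref{E:mult} and \eqref{E:refl}. They are supported on the index $i$ and the coset $c^{-1}(r+A)$. They equal $1$ on the class of $c$ if that class is not omitted, and otherwise they equal $-1$ on all remaining classes. These data determine $i$, the ideal $cA$ and the class of $c$. Hence they determine $c$, and then $r$ modulo $A$. This proves the claim.

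Thus $1,\Gamma(y_1),\dots,\Gamma(y_t)$ are linearly independent over $F_\ell$. A $\ok$-linear relation therefore splits into one between $1$ and $\tpi$ and one for each $y_i$. All of these are trivial by Corollary~\ref{C:one}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:L}]
By Theorem~\ref{T:main} and the triangular form of $p_s$, the number $\tpi$ and the limits of the $p_{\tau,s}$, $\tau\in B_1$, $p\nmid s$, are algebraically independent. As in Lemma~\ref{L:add}, these limits are, up to algebraic factors and summands, the $L(s,D)$ for the characteristic functions $D$ of the classes in $B_1$. These functions form a basis of $\ok^G$ modulo the $\Sigma$-invariant functions. For invariant $D$, the number $L(s,D)$ is a combination of coefficients of $X^{s-1}$ in series $1/e_I(1+X)$, so it lies in $\ok\,\tpi^s$. Finally, the characters non-trivial on $\Sigma$ are linearly independent modulo the invariant functions, because they lie in other eigenspaces of $\Sigma$.
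\end{proof}

\section{Examples}\label{S:ex}

\subsection{The Smallest Level}
Take the classical case with $q=3$ and $\ff=(\theta)$. Then $\tpi$ and the $\Gamma_j(1/\theta,A)$, $j\geq0$, form a transcendence basis at this level. The expansion at $-1/\theta$ comes from $\Gamma(X)\Gamma(-X)=-1/(Xe_A(X))$. The Hurwitz sums $\sum_{a\in A_+}(a+1/\theta)^{-s}$, $s\le\ell$, have transcendence degree only $\ell-\lfloor\ell/3\rfloor$. For instance, $\gamma_3(1/\theta,A)$ is transcendental over the field generated by all of these sums.

\subsection{A Curve of Genus One}
Let $A=\FF_3[\theta,\eta]$ with $\eta^2=\theta^3-\theta-1$, and let $U$ be the kernel of a sign function. The class number is $1$ and $w=2$. For $\ff=(\theta)$ we have $A/\ff=\FF_9$ and $h=4$. So $\tpi$ and the coefficients of order at most $\ell$ at rational points of level $\ff$ have transcendence degree $1+4(\ell+1)$. Taking also $x_1=\sqrt\theta$ raises this to $2+13(\ell+1)$.

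\subsection{A Condition on Degrees}
Let $A=\Fq[\theta]$, and let $U$ consist of the monic series of degree divisible by $t$, so that $w=t(q-1)$. For $\ff=(f)$ and $m=0$ the transcendence degree is
\[
1+(\ell+1)\Bigl(t-\frac1{q-1}\Bigr)\#(A/f)^\times.
\]
For $\ell=0$ this is the number that Wei \cite{Wei} obtained for the two-variable Gamma function with denominators $f$ and $q^t-1$.

\end{document}
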